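# The k-in-a-tree problem is polynomial for every fixed k

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a graph and $k$ of its vertices, the $k$-in-a-tree problem asks for an induced tree containing them. Chudnovsky and Seymour gave a polynomial-time algorithm for $k=3$, and the complexity has been open for every fixed $k\ge4$. We give a deterministic polynomial-time algorithm for every fixed $k$, in arbitrary graphs.

## 1. Introduction

Lévêque, Lin, Maffray and Trotignon [12] studied which induced subgraphs with subdivisible edges can be detected in polynomial time. With one exception, every polynomial case they knew followed from brute force or from the *three-in-a-tree* algorithm of Chudnovsky and Seymour [3].

Nearby problems are NP-complete. These include finding a hole through two given vertices [2], even in subcubic graphs [12], and finding an induced subdivided star through four given vertices [5]. This raises the question of whether three-in-a-tree extends to more vertices. The best previous results are as follows.

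- Three-in-a-tree is solvable in time $O(n^4)$ [3], and in near-linear time by Lai, Lu and Thorup [11].
- For fixed $k\ge4$, polynomial algorithms were known only in special classes. Examples are triangle-free graphs for $k=4$ (Derhy, Picouleau and Trotignon [5]), graphs of girth at least $k$ (Liu and Trotignon [13]), and claw-free graphs (Fiala, Kamiński, Lidický and Paulusma [7]).
- With $k$ part of the input, the problem is NP-complete (Derhy and Picouleau [4]). It is W[1]-hard in $k$, and has no $n^{o(k)}$ algorithm under the Exponential Time Hypothesis (Gomes, dos Santos, da Silva and Szwarcfiter [9]).

Four-in-a-tree in general graphs was left open in [4, 5]. The question for all fixed $k\ge 4$ is recorded as open in [9, 11]. We settle it.

**Theorem 1.** *There is a deterministic algorithm that, given an $n$-vertex graph $G$ and a set $Z$ of $k$ vertices, finds an induced tree containing $Z$ or reports that none exists. It runs in time $n^{f(k)}$, where $f(k)=2^{2^{O(k)}}$.*

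By [9], the exponent must grow with $k$ unless FPT = W[1]. The standard use of three-in-a-tree in detection problems now extends to vertices of any degree.

**Corollary 2.** *Fix a graph $H$ and a vertex $v$ of $H$. One can decide in polynomial time whether $G$ has an induced subgraph obtained from $H-v$ by adding a tree and one edge from each neighbour of $v$ to that tree.*

*Proof.* Try all choices of the copy of $H-v$ and of the tree ends of the added edges, checking their adjacencies. Delete the copy and all its other neighbours, and apply Theorem 1. ∎

For $H=K_{2,3}$ and $v$ of degree three, this is theta detection [3].

**Method.** Order the vertices as $v_1,\dots,v_n$, and let $T$ be the lexicographically least solution. In the graph induced by $T\cup\{v_1,\dots,v_t\}$, each vertex of $T$ with index above $t$ lies in every solution. We prove that a long sequence of such vertices forces a separation given by the neighbourhoods of boundedly many vertices of $T$ (Theorem 3). A dynamic program over these separations then rebuilds $T$ (Section 3). Sections 4–6 prove Theorem 3.

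Using a lexicographically least solution to keep a dynamic program consistent is an idea from the container method [1]. Section 4 adapts Pósa's rotations [14], and Section 5 adapts the augmenting-path proof of Menger's theorem. The only external result we use is the Erdős–Szekeres theorem [6]: any sequence of $m^2$ distinct numbers has a monotone subsequence of length $m$.

## 2. The separation theorem

Graphs are finite and simple. We identify a vertex set with the subgraph it induces, and write $P[x,y]$ for the subpath of a path $P$ between $x$ and $y$.

Fix $G$ and $Z$ with $|Z|=k\ge2$. A *solution* is an induced tree containing $Z$. A vertex is *essential* if it lies in every solution.

Let $T$ be a solution whose leaves all lie in $Z$. Let $K$ consist of $Z$ and the vertices of degree at least three in $T$. Then $T$ has maximum degree at most $k$, and $|K|<2k$. The components of $T-K$ are the *segments*. There are fewer than $2k$ of them, and each is a path whose vertices have degree two in $T$.

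Vertices not in $T$ are *outer*. The *feet* of an outer vertex, or of a set of outer vertices, are its neighbours in $T$. A *rung* is an induced path $Q$ of outer vertices, possibly a single vertex, such that:

- each end of $Q$ has a foot, and no interior vertex has one;
- no vertex of $T$ has two neighbours in $Q$.

A rung *avoids* $X\subseteq T$ if it has no foot in $X$. It *joins* $A$ to $B$ if it has a foot in each. For $A,B,S\subseteq T$, define two quantities.

- $\tau(A,B)$ is the least size of a set $X\subseteq T$ such that no rung avoiding $X$ joins $A$ to $B$.
- $\kappa(S)$ is the least size of a set $X\subseteq T$ such that no rung avoiding $X$, and no edge of $T-X$, joins $S$ to $T\setminus S$.

The function $\tau$ is symmetric and monotone. We use the following immediate bounds throughout:
$$\tau(A,B\cup B')\le\tau(A,B)+\tau(A,B'),\qquad \tau(A,B)\le|B|,$$
$$\kappa(S\cap S')\le\kappa(S)+\kappa(S'),\qquad \kappa(S)=\kappa(T\setminus S)\le|S|.$$

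**Theorem 3.** *There are computable integers $M\ge2k$ and $c\ge1$, depending only on $k$ and bounded by $2^{2^{O(k)}}$, with the following property. Let $w_1,\dots,w_M$ be distinct essential vertices, in this order on a segment $P$. Then there are $S\subseteq T$ and $i\le M-2$ such that*
$$\kappa(S)\le c\qquad\text{and}\qquad P[w_i,w_{i+2}]\subseteq S\cap P\subseteq P[w_1,w_M].$$

## 3. The algorithm

We deduce Theorem 1 from Theorem 3. Put
$$c_1=(M+1)c,\qquad c_2=2k(c_1+1),\qquad c_3=k(3c_2+2k).$$
Let $V(G)=\{v_1,\dots,v_n\}$ and $V_t=\{v_1,\dots,v_t\}$. Give $v_i$ weight $2^i$, so that distinct sets have distinct weights.

A *signature* is a tuple $\sigma=(t,X,X_0,B,\pi)$. Here $0\le t\le n$, the sets $X,B\subseteq V(G)$ are disjoint and have size at most $c_3$, $X_0\subseteq X$, and $\pi$ is a partition of $X$. Let $D_\sigma$ be the union of the components of $G[(V_t\setminus N[X])\cup B]$ that meet $B$. A set $F$ *fits* $\sigma$ if

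- $X_0\subseteq F\subseteq X_0\cup D_\sigma$, and
- $G[F\cup X]$ is a forest whose components induce the partition $\pi$ on $X$.

**Algorithm.** Keep one cell per signature, initially empty. A vertex set is *available* if it has at most one element or is stored in a cell. Perform as many rounds as there are signatures.

In a round, consider every signature $\sigma$ and all sets $F_0,\dots,F_M$ available at the start of the round. Put
$$F=(F_0\cup\dots\cup F_M)\cap(X_0\cup D_\sigma).$$
If $F$ fits $\sigma$, and the cell of $\sigma$ is empty or holds a heavier set, store $F$ there. At the end, output a stored set that is a solution, or answer "no" if there is none.

There are $n^{O(c_3)}$ signatures, so the running time is $n^{O(Mc_3)}$. It remains to show that a solution is found whenever one exists.

Let $T$ be the lightest solution. Its leaves lie in $Z$. Let $G_t=G[V_t\cup T]$, and let $\kappa_t$ be the function $\kappa$ for $T$ in $G_t$. Then $\kappa_{t-1}\le\kappa_t$. A vertex outside $V_t$ is heavier than all of $V_t$, so

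$$\text{every vertex of }T\setminus V_t\text{ is essential in }G_t.\tag{1}$$

A *piece* is a set $S$ such that, for some $t$, we have $S\subseteq T\cap V_t$ and $\kappa_t(S)\le3c_2$.

**Lemma 4.** *Every piece $S$ has a signature $\sigma$ such that $T\cap(X_0\cup D_\sigma)=S$ and $S$ is the lightest set fitting $\sigma$.*

*Proof.* Let $X$ be the union of $K$ and a set witnessing $\kappa_t(S)\le3c_2$. Let $X_0=X\cap S$. Let $B$ consist of the vertices of $S\setminus X$ with a neighbour in $X$, so $|B|\le k|X|\le c_3$. Let $\pi$ be the partition of $X$ induced by $G[S\cup X]$.

Each component of $T-X$ is contained in $S$ or disjoint from it, and those contained in $S$ meet $B$. Hence $S\setminus X\subseteq D_\sigma$, and $S$ fits $\sigma$.

Put $T'=T\setminus(S\cup X)$. We claim that $D_\sigma$ contains no vertex of $T'$ and no neighbour of $T'$. Otherwise there is a path from $S\setminus X$ to $T'$ with interior in $V_t\setminus(T\cup N[X])$. Take a shortest one. It is either an edge of $T-X$, or its interior is a rung of $G_t$ avoiding $X$. Both contradict the choice of $X$. In particular, $T\cap(X_0\cup D_\sigma)=S$.

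Now let $F$ fit $\sigma$. The graph $G[F\cup X\cup T']$ arises from $T$ by replacing the forest $G[S\cup X]$ with another forest. The new forest induces the same partition of $X$ and is attached to $T'$ only through $X$. So the result is a forest in which $X\supseteq Z$ lies in one component. If $F$ were lighter than $S$, that component would be a solution lighter than $T$. ∎

Let $\mathcal K$ be the smallest family that contains the subsets of $T$ of size at most one, and contains every piece covered by at most $M+1$ members of $\mathcal K$.

By Lemma 4, a piece covered by $M+1$ available subsets of $T$ is stored by the end of the next round, and it is never replaced. Distinct pieces have distinct signatures, so there are at least as many rounds as pieces. Thus every member of $\mathcal K$ is available at the end. Since $\kappa_n(T)=0$, the next lemma completes the proof of Theorem 1.

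**Lemma 5.** *If $U\subseteq T\cap V_t$ and $\kappa_t(U)\le c_2$, then $U\in\mathcal K$.*

*Proof.* We use induction on $t$, the case $t=0$ being trivial. Write $\kappa=\kappa_{t-1}$ and $E=T\setminus V_{t-1}$. For a segment $P$, call $Y\subseteq T$ *$P$-free* if $\kappa(Y)\le c_1$ and $Y\cap E\cap P=\emptyset$.

**Claim.** *Let $A\subseteq T\cap V_{t-1}$ and $\kappa(A)\le2c_2$. If $A\cap Y\in\mathcal K$ for every $P$-free $Y$, then $A\in\mathcal K$.*

Call $S\subseteq T$ *good* if $\kappa(S)\le c$ and $A\cap S\in\mathcal K$. Singletons are good. We also have the following rule:

> If $\kappa(S)\le c$ and $S\cap E\cap P$ is covered by at most $M$ good sets $S_j$, then $S$ is good.

Indeed, $Y=S\setminus\bigcup_j S_j$ is $P$-free, and the piece $A\cap S$ is covered by $A\cap Y$ and the sets $A\cap S_j$.

Partition $E\cap P$ into as few consecutive groups as possible, each contained in a good set. Suppose there are more than $M$ groups. By (1), we can apply Theorem 3 in $G_{t-1}$ to the first vertices of the first $M$ groups. The resulting set $S$ is good by the rule, and it contains two consecutive groups. Merging them contradicts minimality. So there are at most $M$ groups, and the rule shows that $T$ is good. This proves the claim.

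Let $P_1,\dots,P_m$ be the segments. We show, by downward induction on $j$, that
$$A=(U\setminus\{v_t\})\cap Y_1\cap\dots\cap Y_j$$
belongs to $\mathcal K$ whenever each $Y_i$ is $P_i$-free. Every such set satisfies $\kappa(A)\le c_2+1+mc_1\le2c_2$.

For $j=m$, the set $Y=(T\cap Y_1\cap\dots\cap Y_m)\setminus K$ lies in $V_{t-1}$ and has $\kappa(Y)\le c_2$. So $Y\in\mathcal K$ by induction on $t$. The piece $A$ is covered by $Y$ and fewer than $2k$ singletons, so $A\in\mathcal K$. The claim gives the step from $j$ to $j-1$.

For $j=0$ we obtain $U\setminus\{v_t\}\in\mathcal K$. Since $U$ is a piece, $U\in\mathcal K$. ∎

## 4. Rotations

We return to the setting of Section 2. The two *sides* of a vertex $x\in T\setminus K$ are the two paths, possibly empty, left when $x$ is deleted from its segment.

Deleting an essential vertex of a segment leaves two loose ends. The next lemma moves one of them along rungs. It can never reach the other.

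**Lemma 6.** *Let $w$ be an essential vertex in the interior of a segment $P$, with sides $L$ and $R$. One can declare certain subsets of $T$ to be $h$-accessible, for $h=0,1,\dots$, so that the following hold.*

*(a) $L$ is $0$-accessible. Every subset of an $h$-accessible set is $h'$-accessible for all $h'\ge h$.*

*(b) If $A$ is $h$-accessible and $\tau(A,B)>2^{h+6}k$, then some $x\in B\setminus(K\cup R)$ has an $(h+1)$-accessible side.*

*Proof.* A *position* is a triple $(F,\rho,\mathcal J)$ with these properties.

- $F$ is an induced forest of $G-w$ with exactly two components. It contains $Z\cup R$, and each vertex of $R$ has the same neighbours in $F$ as in $T-w$.
- The *tip* $\rho$ lies in the component of $F$ not containing $R$.
- $\mathcal J$ is a set of disjoint subpaths of segments other than $P$, called *live* paths. They lie in $F-\rho$, and their interior vertices have degree two in $F$.

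An *exploration of depth $h$* consists of a finite sequence of positions $(F_j,\rho_j,\mathcal J_j)$, a set $X$ with $K\cup\{w\}\subseteq X\subseteq T$, and a possibly empty subpath $I(P')$ of each segment $P'\ne P$. Writing $U$ for the set of tips, we require:

- **(E1)** $F_j\subseteq X\cup R\cup\{\rho_1,\dots,\rho_j\}\cup\bigcup\mathcal J_j$. The first two and last two vertices of every live path lie in $X$.
- **(E2)** Every outer tip is adjacent to an earlier tip.
- **(E3)** $L\subseteq U$ and $P'\setminus I(P')\subseteq U\cup X$. Each nonempty $I(P')$ lies within a live path of every position.
- **(E4)** $|X|\le2^{h+6}k$ and $|\mathcal J_j|\le2^{h+1}k$.

A subset of $T$ is *$h$-accessible* if it lies in $U\cup X$ for some exploration of depth $h$.

For (a), list the vertices $v$ of $L$ in order towards $w$. For each, take the position with tip $v$ and forest $T\setminus(P[v,w]\setminus\{v\})$, in which all segments other than $P$ are live. Put $I(P')=P'$. Let $X$ consist of $K$, $w$, and the first two and last two vertices of each live path. This is an exploration of depth $0$.

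For (b), take an exploration of depth $h$ with $A\subseteq U\cup X$. Some rung avoiding $X$ has a foot in $U$ and a foot $x\in B$. Orient it so that its last vertex is adjacent to $x$. Let $(F,\rho,\mathcal J)$ be the *first* position whose tip has a neighbour on this rung. Let $Q$ be the final subpath of the rung starting at the last neighbour of $\rho$.

By (E1), (E2) and the choice of position, $Q$ is disjoint from $F$. Its neighbours in $F$ lie in $\{\rho\}\cup R\cup\bigcup\mathcal J$, and each has exactly one neighbour in $Q$.

*Attaching the rung.* Let $Q'$ be a nonempty initial subpath of $Q$. For each $J\in\mathcal J$ containing a foot of $Q'$, the *zone* of $J$ runs from the predecessor of the first such foot to the successor of the last. By (E1) the zone lies in the interior of $J$. Deleting it leaves two nonempty paths, the *halves* of $J$. To *attach* a half means to put back the two zone vertices nearest to it. This creates exactly one connection between that half and $Q'$.

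Delete all zones from $F$, and call the resulting components *parts*. Let $C_\rho$ and $C_R$ be the parts containing $\rho$ and $R$. Form an auxiliary tree whose nodes are the parts, with one edge for each zone and one extra edge $C_\rho C_R$.

Let $C$ be a part on the same side of the extra edge as $C_R$. Root the auxiliary tree at $C$. Define $F(C)$ by taking all parts and $Q'$, and attaching at each zone the half farther from the root. Ignoring edges from $Q'$ to $R$, every part other than $C$ is connected to $Q'$ exactly once, with $C_\rho$ connected through $\rho$. Apart from those edges, then, $F(C)$ is a forest with two components, one of which is $C$.

Suppose $Q$ has a foot in $R$. Take $F(C_R)$ for $Q'=Q$, choose the foot in $R$ farthest from $w$, and delete the vertices of $R$ between it and $w$. The result is a solution avoiding $w$, a contradiction. So $Q$ has no foot in $R$. In particular $x\notin R$, and every $F(C)$ is an induced forest.

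*Extending the exploration.* For every $Q'$ and every zone, add to $X$ the vertices of its live path $J$ at distance at most three along $J$ from the first or last foot. The paths $Q'$ have at most two different sets of feet, so at most $28|\mathcal J|$ vertices are added. Then append the following positions, in order.

1. For each $Q'$, in order of increasing length, append $F(C_R)$ with the last vertex of $Q'$ as tip. The live paths are all halves and all paths of $\mathcal J$ without a zone.

   In steps 2 and 3 we take $Q'=Q$.

2. For each zone, choose a root $C$ as follows. If the zone is on the same side of the extra edge as $C_\rho$, take $C=C_R$. Otherwise take the end of its auxiliary edge farther from $C_R$.

   In both cases the unattached half $H$ at this zone is a pendant path of $F(C)$, in the component not containing $R$. List the vertices $v$ of $H$ in order towards the zone. For each, append $F(C)$ with the vertices of $H$ beyond $v$ deleted, and with tip $v$. The live paths are those of step 1 except $H$.

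3. For each zone, orient its path $J$ so that the half attached in $F(C_R)$ comes last. List the zone vertices $v$ outside the enlarged $X$ in order. For each, let $v'$ be the last foot of $Q$ on $J$ at or before $v$. Append $F(C_R)\cup J[v',v]$ with tip $v$ and the live paths of step 1. Here $J[v',v]$ is a pendant path hanging from $Q$, and its vertices other than $v$ are earlier tips or lie in $X$.

Finally, if the path of $\mathcal J$ containing $I(P')$ has a zone, intersect $I(P')$ with the half other than $H$.

Every vertex of a new forest that is not live and not in $X\cup R$ is the current tip or an earlier one. The ends of the halves were added to $X$. So (E1) holds. Condition (E2) is clear, and (E4) holds for $h+1$. Each zone and its half $H$ now lie in $U\cup X$, while the other half lies within a live path of every new position. So (E3) holds.

If $x\in P$, then $x\in L$, and one side of $x$ lies in $L$. Otherwise $x$ lies in a segment $P'\ne P$. If $x$ was in $I(P')$, then it lies in a zone, so in any case $x$ is outside the new $I(P')$. One side of $x$ therefore misses $I(P')$, and that side is $(h+1)$-accessible. ∎

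## 5. A Menger-type lemma for induced forests

Induced versions of Menger's theorem are known for sparse graphs [8, 10]. In the next lemma the paths are allowed to merge, and no sparsity is needed.

Let $P_1,\dots,P_r$ be disjoint induced paths in a graph $H$, with no edges between them. The path $P_i$ runs from a *source* $s_i$ to a *sink* $t_i$. Define outer vertices, feet and rungs with $\bigcup_i P_i$ in place of $T$. Assume that no source or sink has an outer neighbour.

Let $w$ be an interior vertex of $P_1$. A *bypass* is an induced forest of $H-w$ that contains all sources and has exactly one sink in each component.

**Lemma 7.** *Suppose there is no bypass. Then there are vertices $p_i\in P_i$, with $p_1=w$, and a set $X\subseteq\bigcup_iP_i$ of size at most $6r^2$ containing them, with the following property. Call a vertex of $P_i$ early if it precedes $p_i$, and late if it follows $p_i$. Then no rung avoiding $X$ has both an early foot and a late foot.*

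*Proof.* A *frame* at an outer vertex $y$ consists of a set $F\subseteq V(H)\setminus\{w\}$ containing $y$ and all sources, together with disjoint paths $J_1,\dots,J_r$ in $F-y$. Let $F^\circ$ be $H[F]$ with the edges between $y$ and $\bigcup_iJ_i$ removed. We require:

- $F^\circ$ is a forest, and each component contains exactly one of $y,t_1,\dots,t_r$;
- $J_i$ is a nonempty final subpath of $P_i$, possibly preceded by one outer vertex;
- no vertex of $J_i$ except the first has a neighbour in $F^\circ$ outside $J_i$.

An index $i$ is *vacant* if $J_i$ is a component of $F^\circ$ containing no source. Let $S$ be the set of indices $i$ such that $y$ has a neighbour on $J_i$. For $i\in S$, let $u_i$ and $v_i$ be the first and last such neighbours.

**Claim 1.** *Every $i\in S$ is non-vacant, and $u_i,v_i$ are distinct and consecutive on $J_i$.*

Suppose $i$ violates this. For every other $j\in S$, delete the vertices of $J_j$ after $u_j$. If $i$ is vacant, delete the vertices of $J_i$ before $v_i$. Otherwise delete those strictly between $u_i$ and $v_i$. What remains of $F$ induces a bypass, a contradiction. This proves Claim 1.

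For $i\in S$, the *arm* $A_i$ is the part of $J_i$ strictly before $u_i$. The *guards* of the frame are the vertices $v_i$ and their predecessors $v_i^-$ on $P_i$, for $i\in S$. Note that $u_i=v_i^-$ unless $u_i$ is outer.

*Moves.* An outer vertex $z\notin F$ is *clean* for the frame if all its neighbours in $F$ lie in $\{y\}\cup\bigcup_iJ_i$. It *touches* the frame if one of the following holds.

- **(M1)** $S=\{i\}$, and $z$ has a neighbour in $A_i$.
- **(M2)** (M1) fails, $z$ is adjacent to no $u_i$, and $z$ has a neighbour in $\{y\}\cup\bigcup_{i\in S}A_i$.
- **(M3)** $S=\{i\}$, and $u_i$ is the unique neighbour of $z$ in $A_i\cup\{u_i,y\}$.

If $z$ is clean and touches the frame, we build a frame at $z$. First add $z$ to $F$. Next *cut* every arm $A_i$ containing a neighbour of $z$, by deleting the vertices of $J_i$ after the first such neighbour, up to and including $u_i$. Then proceed as follows.

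- In case (M1), replace $J_i$ by $y\,v_i\cdots t_i$.
- In case (M3), and in case (M2) with $z$ adjacent to $y$, do this for every $i\in S$: delete $v_i$, and replace $J_i$ by its part after $v_i$.
- In case (M2) with $z$ not adjacent to $y$, choose one cut arm $A_j$ and replace $J_j$ by $v_j\cdots t_j$. Treat the other indices of $S$ as in the preceding item.

To see that this is a frame, note that for $i\in S$ the component of $t_i$ has been split into a final subpath and an initial tree without a sink. The initial tree is joined to $z$ if its arm was cut, and to $y$ otherwise. In the first and third items, the tree containing $y$ is joined to exactly one final subpath. In the second item it is joined to $z$, directly or through $u_i$. All other edges at $z$ go to the new paths $J_i$ and are absent from the new $F^\circ$.

Vacant indices stay vacant. A move of type (M2) or (M3) creates at least $|S|/2$ new vacant indices, because $|S|\ge2$ in the third item.

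*Trails.* Suppose an outer vertex $y$ has a neighbour on $P_1$ before $w$, and let $x$ be the first. The *initial frame* at $y$ has $J_1$ equal to the part of $P_1$ after $w$, has $J_i=P_i$ for $i\ge2$, and has $F=\{y\}\cup P_1[s_1,x]\cup\bigcup_iJ_i$. Index $1$ is vacant in it.

A *trail* is a sequence of frames $\Phi_1,\dots,\Phi_l$ at vertices $y_1,\dots,y_l$ that starts with an initial frame and proceeds by moves. The vertices $y_j$ of trails are called *reachable*. We use a superscript $j$ for the data of $\Phi_j$.

Call $j$ *guarded* if $j=l$ or the move from $\Phi_j$ is not of type (M1). The *guards of the trail* are the guards of the frames $\Phi_j$ with $j$ guarded. Counting vacant indices, the sum of $|S^j|$ over guarded $j<l$ is at most $2r$. So a trail has at most $6r$ guards.

**Claim 2.** *Let $z$ be an outer vertex adjacent to no guard of a trail. Suppose $z$ is adjacent to $y_l$, or to a vertex of $P_i$ before $v_i^l$ for some $i\in S^l$. Then $z$ is reachable.*

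Suppose not. Then $z$ lies in none of the frames and has no neighbour on $P_1$ before $w$. We prove two statements by induction on $j$.

(i) The vertex $z$ is clean for $\Phi_j$, and hence does not touch it.

(ii) The vertex $z$ has no neighbour in an arm of $\Phi_j$. If $j$ is guarded, then $z$ is also non-adjacent to $y_j$ and to all $u_i^j,v_i^j$.

Statement (i) is clear for $j=1$. For $j+1$ it follows from (i) and (ii) for $j$ and the description of the moves.

If $j$ is unguarded, (ii) holds because (M1) fails for $z$. Let $j$ be guarded. The vertices $v_i^j$ are guards, and so is $u_i^j$ unless it is outer. If it is outer, then $u_i^j=y_h$ for an unguarded $h<j$ with $S^h=\{i\}$ and $v_i^h=v_i^j$. In that case $u_i^h=(v_i^j)^-$ is a guard of the trail. So if $z$ were adjacent to $y_h$, it would touch $\Phi_h$ by (M1) or (M2).

Thus $z$ is adjacent to no $u_i^j$. Since $z$ does not touch $\Phi_j$, statement (ii) follows. This completes the induction.

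By (ii), $z$ is not adjacent to $y_l$. So it has a neighbour $x\in P_i$ before $v_i^l$, where $i\in S^l$. Here $i\ne1$ by Claim 1, so $x\in J_i^1$.

Let $j$ be the last index with $x\in J_i^j$. Then $i\in S^j$ and $x\in A_i^j\cup\{u_i^j,v_i^j\}$. By (ii), $j$ is unguarded, and so $x=u_i^j$. Since (M3) fails for $z$, the vertex $z$ is adjacent to $y_j$.

Let $j'>j$ be the next index with $i\in S^{j'}$, which exists because $i\in S^l$. The first vertex of $J_i^{j'}$ is $y_j$. Either it lies in $A_i^{j'}$, or this arm is empty, in which case $y_j=u_i^{j'}$ and $j'$ is guarded. Both contradict (ii). This proves Claim 2.

*The separator.* Put $p_1=w$. For $i\ge2$, let $p_i$ be the last vertex of $P_i$ with a reachable neighbour, or $s_i$ if there is none. In the former case, choose a shortest trail with $y_l$ adjacent to $p_i$. All neighbours of $y_1,\dots,y_{l-1}$ on $P_i$ precede $p_i$, so $p_i\in J_i^l$ and $v_i^l=p_i$.

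Let $X$ consist of the $p_i$ and the guards of the chosen trails. Then $|X|\le r+6r(r-1)\le6r^2$.

Reachable vertices have no late feet; for $P_1$ this follows from Claim 1. Consequently no guard of any trail is late. By Claim 2 and the definition of initial frames, every outer vertex with an early foot and no foot in $X$ is reachable.

Suppose a rung $z_1\cdots z_m$ avoiding $X$ has an early foot and a late foot, with $z_1$ adjacent to the early one. Then $z_1$ is reachable, so the late foot belongs to $z_m\ne z_1$. Hence $z_m$ is not reachable, and therefore all its feet are late. So none of $z_2,\dots,z_m$ is adjacent to a guard of any trail. Claim 2 now shows that they are all reachable, one after another. This is a contradiction. ∎

## 6. Proof of Theorem 3

Let $W=\{w_1,\dots,w_M\}$. A *cable* of *width* $r$ and *order* $\nu$ consists of the following data:

- disjoint oriented subpaths $I_1,\dots,I_r$ of segments, called *tracks*;
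- a partition of each $I_j$ into consecutive nonempty subpaths $I_j^1,\dots,I_j^\nu$, called *blocks*;
- a connected graph $\Lambda$ on $[r]=\{1,\dots,r\}$.

We require that $I_1\subseteq P[w_1,w_M]$, that every block of $I_1$ meets $W$, and that
$$\tau(I_j^a,I_{j'}^a)\ge\nu\qquad\text{for all }jj'\in E(\Lambda)\text{ and all }a.$$
The $a$-th *slab* is $B_a=\bigcup_jI_j^a$. Discarding slabs at either end, or merging consecutive slabs, gives a cable of smaller order.

We show that a cable of large order either yields the required set $S$ or can be widened, and that its width is bounded.

Put $q=2^{16k+6}k$. A cable is *tight* if $I_1$ is its only track in $P$, no edge joins two tracks, and
$$\tau\Big(\bigcup_{b<a}B_b,\ \bigcup_{b>a}B_b\Big)\le4kq\qquad\text{for every }a.\tag{2}$$

### 6.1 Tightening a cable

**Lemma 8.** *Let $r\le4k$ and $\nu\ge q$. If there is a cable of width $r$ and order $8k(\nu+1)$, then $r<4k$ and there is a tight cable of width $r$ and order $\nu$.*

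*Proof.* Keep only the first $\mu=2r(\nu+1)$ slabs. Fix $a$ with $r+2\le a\le\mu-2r$, and choose $w\in W\cap I_1^a$. Apply Lemma 6, with $L$ the side of $w$ containing the earlier blocks of $I_1$.

Call a block *$h$-hit* if it contains a vertex outside $R$ with an $h$-accessible side. If $I_j^b$ is $h$-hit, then the part of $I_j$ before it or the part after it is $h$-accessible. If $I_j^b$ is $h$-accessible, $h\le16k$ and $jj'\in E(\Lambda)$, then $I_{j'}^b$ is $(h+1)$-hit. Following a path in $\Lambda$ gives:

(∗) Suppose $I_j^b$ is $h$-accessible or $h$-hit, with $h\le3r$ and $r<b\le\mu-r$. Then for each $j'\ne j$, some $I_{j'}^{b'}$ with $|b'-b|<r$ is $(h+r)$-hit.

The blocks $I_1^b$ with $b>a$ lie in $R$, so they are never hit. Hence (∗) implies:

(∗∗) If $a+r\le b\le\mu-r$, then no block $I_j^b$ is $3r$-hit, and none with $j\ne1$ is $3r$-accessible.

The block $I_1^{a-1}$ is $0$-accessible. By (∗), every track $I_j$ with $j\ne1$ has an $r$-hit block with index between $a-r$ and $a+r-2$.

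Such a track cannot lie in $R$, since it has a hit block. It cannot lie in $L$, by (∗∗). So $I_1$ is the only track in $P$. If another segment contained three tracks, an $r$-accessible side of a vertex in the middle one would contain a whole other track, contrary to (∗∗). Thus each segment contains at most two tracks, and $r<4k$.

By (∗∗), the part of $I_j$ after the $r$-hit block above is not $r$-accessible. So $A_j=\bigcup_{b<a-r}I_j^b$ is $r$-accessible. This also holds for $j=1$. Lemma 6(b) and (∗∗) give $\tau(A_j,B_{a+r}\cup\dots\cup B_{\mu-r})\le q$. Summing over $j$,
$$\tau\big(B_1\cup\dots\cup B_{a-r-1},\ B_{a+r}\cup\dots\cup B_{\mu-r}\big)\le rq.$$

This holds for every $a$ in the stated range. Discard the first $r$ and last $r$ slabs, and merge the rest in consecutive groups of $2r$. The resulting cable is tight and has order $\nu$. ∎

### 6.2 Cutting a cable

**Lemma 9.** *There is a computable $\ell=2^{O(k\log k)}$ with the following property. Take a tight cable of width $r<4k$ and order $\nu$. Let $C$ be a union of $\ell$ consecutive slabs, and let $O=T\setminus\bigcup_jI_j$. If*
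$$\nu>\tau(C,O)+4kq\ell+100k^2,$$
*then there is a set $S$ as in Theorem 3, with the bound $\kappa(S)\le2\nu$.*

*Proof.* Put $g'=2r(2^r+1)$ and $g=((r!)^2+1)g'$. Let $\ell$ be the value of $(2g+1)(2r+5)$ at $r=4k$.

Let $X_0$ be the union of a set witnessing $\tau(C,O)$ and of sets witnessing (2) at each slab of $C$. Then $|X_0|+6r^2<\nu$. By construction:

(†) If a rung avoids $X_0$ and has a foot in a slab of $C$ other than the first or last, then all its feet lie in two consecutive slabs.

Take $2g+1$ consecutive disjoint *windows* in $C$, each consisting of $2r+5$ consecutive slabs. For a window with central slab $B_a$, let $H$ be the graph induced by the window together with all rungs that avoid $X_0$ and have a foot in $B_{a-r}\cup\dots\cup B_{a+r}$. Let $P_j$ be the part of $I_j$ in the window, and choose $w\in W\cap I_1^a$.

By (†), all feet of outer vertices of $H$ lie in the window and outside its first and last slabs. So we are in the setting of Section 5.

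Outer vertices belonging to different windows are distinct and non-adjacent. Otherwise the union of a rung of one window and a rung of the other would be connected. Take a shortest path in this union between a vertex with a foot in the first window and a vertex with a foot in the second. It is a rung violating (†).

Call a window *open* if it has a bypass, and also has a bypass when the roles of sources and sinks are exchanged.

**Step 1. No $g$ consecutive windows are all open.**

Suppose they are. Consider a run of consecutive windows. Its sources are those of its first window, and its sinks are those of its last. For $A,A'\subseteq[r]$, a *routing* from $A$ to $A'$ is an induced forest on vertices of the run's graphs $H$ such that:

- its sources and sinks are exactly those indexed by $A$ and $A'$, respectively;
- each component contains exactly one sink.

A routing from $A$ to $A'$, followed in the next run by one from $A'$ to $A''$, is a routing from $A$ to $A''$. A single window offers three kinds of routing.

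- *Idle.* The paths $P_j$ with $j\in A$ route $A$ to $A$.
- *Bypass.* A bypass defines a map $f:[r]\to[r]$, sending each source to the sink in its component. Its paths from $s_j$ to $t_{f(j)}$, for $j\in A$, route $A$ to $f(A)$ and avoid $w$.
- *Slide.* Let $j\in A$, $j'\notin A$ and $jj'\in E(\Lambda)$. Take a rung $Q$ avoiding $X_0$ that joins $I_j^a$ to $I_{j'}^a$. For each $i\in A$, keep $P_i$ up to the first foot of $Q$ on it, or all of $P_i$ if there is no such foot. Add $Q$, and add $P_{j'}$ from the last foot of $Q$ onwards. This routes $A$ to a nonempty subset of $(A\setminus\{j\})\cup\{j'\}$.

Suppose $r!$ of the windows have bypasses with the same bijective map $f$. Use these bypasses and idle elsewhere. Since $f^{r!}$ is the identity, we obtain $r$ disjoint induced paths, with no edges between them and with the same pairs of ends as before. Substituting them into $T$ gives a solution missing an essential vertex, which is impossible.

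A reversed bypass with a bijective map is also a forward one. So at most $(r!)^2$ windows have a bijective bypass in either direction. Hence there are $g'$ consecutive windows in which all bypass maps, in both directions, are non-injective. In particular $r\ge2$.

Within this run, any $A$ with $|A|\ge2$ can be routed to a smaller set in $2^r$ windows. Indeed, a bypass in the last of these windows identifies two indices. Choose a set $A^*$ of size $|A|$ containing both.

Since $\Lambda$ is connected, $A$ can be changed into $A^*$ by repeatedly replacing an element with an adjacent non-element. To exchange an element of $A\setminus A^*$ for one of $A^*\setminus A$, shift the elements along a path between them, starting at the far end. A shortest sequence of replacements has fewer than $2^r$ steps. Carry it out by slides. Either a slide already makes the set smaller, or we reach $A^*$ and use the bypass.

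In the first $g'/2$ windows we can therefore route $[r]$ to a singleton, starting with a bypass, and then slide that singleton to $\{1\}$. Do the same backwards in the last $g'/2$ windows. The two routings together form an induced tree $Y$. It misses an essential vertex of the first window, and all $2r$ sources and sinks of the run are leaves of $Y$.

Delete the run from $T$. Each remaining component is adjacent to at least one of these $2r$ leaves and to no other vertex of $Y$. Each of these leaves has exactly one neighbour in the remainder of $T$. Keep one such leaf per component and delete the others. What is left of $Y$, together with the components, is a solution missing an essential vertex. This contradiction proves Step 1.

**Step 2. The separation.**

Choose a non-open window among the first $g$, with central slab $B_a$. The conclusion of Lemma 7 is unchanged by reversing the paths. So we obtain vertices $p_j$ and a set $X$ as in that lemma.

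If $jj'\in E(\Lambda)$, no slab $B_b$ with $|b-a|\le r$ lies strictly between the slabs of $p_j$ and $p_{j'}$. For some rung avoiding $X_0\cup X$ joins $I_j^b$ to $I_{j'}^b$; it lies in $H$, and it would have an early foot and a late foot. Since $p_1\in B_a$, induction on the distance from $1$ in $\Lambda$ shows that every $p_j$ lies in a slab with index between $a-r+1$ and $a+r-1$.

In the same way, obtain $p'_j$ and $X'$ from a non-open window among the last $g$. Let $S$ be the union, over $j$, of the parts of $I_j$ strictly between $p_j$ and $p'_j$. Every edge of $T$ leaving $S$ has an end in $X\cup X'$.

Suppose a rung avoiding $X_0\cup X\cup X'$ joins $S$ to $T\setminus S$. By (†), its feet lie in two consecutive slabs. By symmetry, assume that it has a foot before some $p_j$ on $I_j$. That foot has slab index at most $a+r-1$, while its foot in $S$ has slab index at least $a-r+1$. So the rung has a foot in $B_{a-r}\cup\dots\cup B_{a+r}$, and it lies in $H$. It has an early foot and a late foot there, a contradiction.

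Thus $\kappa(S)\le|X_0|+12r^2\le2\nu$. Finally, $S\cap P$ is a subpath of $I_1\subseteq P[w_1,w_M]$. It contains the part of $I_1$ in the middle window, and hence three consecutive vertices of $W$. ∎

### 6.3 Widening a cable

**Lemma 10.** *Let $r\le4k$ and $\nu\ge\max(q,\ell)$, and suppose there is a cable of width $r$ and order $\nu^5$. Then $r<4k$. Moreover, either there is a set $S$ as in Theorem 3 with the bound $\kappa(S)\le2\nu^4$, or there is a cable of width $r+1$ and order $\nu$.*

*Proof.* Note that $\nu\ge q>200k^2$. By Lemma 8, $r<4k$ and there is a tight cable of width $r$ and order $\nu^4$. Choose in it $24k^2\nu^2$ disjoint *sections*, each a union of $\ell$ consecutive slabs. Let $O=T\setminus\bigcup_jI_j$.

If some section $C$ has $\tau(C,O)\le2k+24k^2\nu^3$, then Lemma 9 gives $S$. So assume that none does.

The set $O\setminus K$ consists of at most $6k$ subpaths of segments. By subadditivity, each section $C$ has an index $j$ and one of these subpaths $I$ with $\tau(C\cap I_j,I)\ge\nu^3$. There are at most $24k^2$ pairs $(j,I)$, so $\nu^2$ sections share the same pair.

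We assign disjoint subpaths $I_C$ of $I$ to these sections so that $\tau(C\cap I_j,I_C)\ge\nu$. Repeatedly take the shortest initial subpath of what remains of $I$ on which some unassigned section reaches the value $\nu$, and assign it to that section. Adding a vertex raises $\tau$ by at most one, so every unassigned section has value at most $\nu$ on this subpath. Its value on the remainder therefore drops by at most $\nu$. Since all values start at $\nu^3$ or more, all $\nu^2$ sections receive a subpath.

By the Erdős–Szekeres theorem, we can orient $I$ so that $\nu$ of these sections occur in the same order as their subpaths. Merge the old slabs into $\nu$ slabs, each containing one of these sections. Divide $I$ into $\nu$ blocks, each containing the corresponding subpath. Add $I$ as track $r+1$, and join $r+1$ to $j$ in $\Lambda$. This is a cable of width $r+1$ and order $\nu$. ∎

*Proof of Theorem 3.* Put
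$$\nu_0=\max(q,\ell),\qquad M=\nu_0^{5^{4k}},\qquad c=2M.$$
Then $M$ and $c$ are at most $2^{2^{O(k)}}$. Dividing $P[w_1,w_M]$ into $M$ blocks, each containing one $w_i$, gives a cable of width $1$ and order $M$.

If the required set $S$ does not exist, then $4k-1$ applications of Lemma 10 give a cable of width $4k$ and order $\nu_0^5$. This contradicts the first assertion of Lemma 10. ∎

This completes the proof of Theorem 1.

## 7. Open questions

Our exponent is doubly exponential in $k$, while the conditional lower bound of [9] is linear. Can $k$-in-a-tree be solved in time $n^{O(k)}$?

The algorithm computes the lexicographically least solution for any prescribed vertex order, and property (1) depends on that choice of weights. Can a solution with the fewest vertices be found in polynomial time for fixed $k$?
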